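\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Ew}{\mathbb E_w}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle\!\langle#1\rangle\!\rangle}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\title{Two-Sided Ramanujan Lifts of Every Graph\\ from the Free Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every finite connected graph has a two-sided Ramanujan $N$-lift for every sufficiently large $N$, and that such a lift can be found in deterministic polynomial time. The graph need not be regular or bipartite. If it has at least two independent cycles, the new eigenvalues stay $N^{-0.666}$ inside both edges of the spectrum of the universal cover, which is more than the Tracy--Widom scale $N^{-2/3}$. The algorithm replaces the free model by a finite lift a few edges at a time, following the derandomization method of Wang, Lau and Zhou.
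\end{abstract}

\section{Introduction}

Let $G$ be a finite connected graph, possibly with loops and parallel edges. An \emph{$N$-lift} of $G$ replaces each vertex by $N$ copies and each edge by a perfect matching between the copies of its endpoints. The lift inherits the adjacency eigenvalues of $G$, and its other eigenvalues are called \emph{new}. Let $\rho$ be the spectral radius of the universal covering tree of $G$. For a $k$-regular graph, $\rho=2\sqrt{k-1}$. The lift is \emph{two-sided Ramanujan} if all new eigenvalues lie in $[-\rho,\rho]$. By the Alon--Boppana--Greenberg bound~\cite{Gre95}, no smaller fixed interval works for large $N$.

Hall, Puder and Sawin~\cite{HPS18}, extending Marcus, Spielman and Srivastava~\cite{MSS15}, proved that every loopless graph has, for every $N$, an $N$-lift whose new eigenvalues are at most $\rho$. This gives two-sided lifts of bipartite graphs, and they left the two-sided problem open for other graphs. For $N=2$ and regular $G$ it is the Bilu--Linial conjecture~\cite{BL06}, recently disproved by Xu~\cite{Xu26} in degree three and by Beiruty~\cite{Bei26} in all degrees. So some graphs have no two-sided Ramanujan $2$-lift. We show that for each graph this failure is confined to finitely many $N$.

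\subsection{Technical Review}

{\bf Near-Ramanujan Lifts:} Bordenave and Collins~\cite{BC19} proved that the new eigenvalues of a random $N$-lift are at most $\rho+o(1)$ in absolute value. O'Donnell and Wu~\cite{OW20}, building on~\cite{MOP20}, gave a deterministic construction with bound $\rho+\varepsilon$. For $2$-lifts of graphs of maximum degree $k$, the best general bound known to us is $\sqrt{5(k-1)}$~\cite{Bei26b}.

{\bf Regular Graphs:} Huang, McKenzie and Yau~\cite{HMY25} proved that the extreme nontrivial eigenvalues of a random regular graph have Tracy--Widom fluctuations of order $N^{-2/3}$. Hence non-bipartite Ramanujan graphs exist in every degree. A recent preprint of OpenAI~\cite{OAI26} constructs them in deterministic polynomial time. These are the closest earlier results. They concern regular graphs, and the output is not required to cover a given graph.

{\bf The Free Model:} Wang, Lau and Zhou~\cite{WLZ26} derandomize sharp matrix concentration inequalities as follows. They start from the free operator that models a random matrix and swap its pieces for finite ones. Each swap is chosen by a potential that can be evaluated because the undecided part is free. Among their applications are lifts with relative error $\tilde O(k^{-1/6})$ when the maximum degree $k$ is at least polylogarithmic in the size of the lift. Related potentials have since been used for matrix discrepancy~\cite{EJ26,Kat26}.

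\subsection{Our Results}

\begin{theorem}[Two-Sided Ramanujan Lifts]\label{t:main}
Let $G$ be a finite connected graph with more edges than vertices. For every $N\ge N_0(G)$, there is an $N$-lift of $G$ whose new eigenvalues satisfy
\[
|\lambda|\le\rho-N^{-0.666}.
\]
For fixed $G$, a deterministic algorithm finds such a lift in time polynomial in $N$.
\end{theorem}

Any other connected graph has at most one cycle. Its universal cover is itself or a $\mathbb Z$-cover, so $\rho$ is its largest eigenvalue and every lift is two-sided Ramanujan. Thus the problem is settled for all graphs and all large $N$.

A possibly irregular graph is called Ramanujan if its eigenvalues, apart from the Perron eigenvalue and its negative, lie in $[-\rho,\rho]$. The lifts in Theorem~\ref{t:main} are connected, because $\rho$ is at most the Perron eigenvalue of $G$.

\begin{corollary}[Irregular Ramanujan Graphs]
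Every connected Ramanujan graph with more edges than vertices has a connected Ramanujan $N$-lift for all large $N$.
\end{corollary}

Taking $G=K_{k+1}$ gives the following. By~\cite{HMY25}, a random regular graph satisfies this bound with probability tending to zero.

\begin{corollary}[Beyond the Tracy--Widom Scale]
For fixed $k\ge3$ and all large $N$, one can construct in deterministic polynomial time a simple $k$-regular graph on $(k+1)N$ vertices whose nontrivial eigenvalues are at most $2\sqrt{k-1}-N^{-0.666}$ in absolute value.
\end{corollary}

The threshold $N_0$ and the exponent of the running time depend on $G$, and we have not optimized them. We make no claim about gaps inside the spectrum of the tree.

\subsection{Proof Overview}

{\bf Swapping the Free Model:} The free model of a lift is the universal cover. As in~\cite{WLZ26}, we replace it gradually. Each round fixes one pair of each matching, and the unmatched half-edges, called \emph{stubs}, remain attached to trees. The state is a finite matrix $E$ on the stubs, which records how the Green's function differs from that of the tree. A round is a Schur complement, and it creates no unwanted eigenvalue if its pivot block is small. Completing a graph by trees is also central in~\cite{BHY19,HMY25}, and to our knowledge~\cite{OAI26} also adds edges while controlling matrices at the spectral edge.

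{\bf Tracking the Free Trajectory:} Under a random round, the first three traces of $E$ follow closed recursions, which we solve explicitly. This is a discrete form of the method of characteristics for local laws~\cite{vSW19}. Our potential measures the distance to this solution, together with higher moments and the sizes of individual rows.

{\bf Crossing the Edge:} We use the tree at a parameter slightly \emph{above} $\rho$, where the recursions are stable, but aim for a bound slightly \emph{below} $\rho$. The mismatch appears as a small diagonal in $E$, which would grow until the pivots became singular. We cancel it by biasing the random round during one short window. One bias serves both ends of the spectrum.

\section{Lifts and the Universal Cover}

Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $G$. A symmetric matrix is \emph{balanced} if it is nonsingular and has equally many positive and negative eigenvalues. We use Haynsworth's formula: the inertia of a symmetric matrix is the inertia of a nonsingular principal block plus that of its Schur complement.

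\subsection{Green's Functions at the Edge}

Each edge gives two directed edges $a,\bar a$, with origin $o(a)$ and end $o(\bar a)$. Write $a\to b$ if $o(b)=o(\bar a)$ and $b\ne\bar a$. The \emph{core} of $G$ is obtained by repeatedly deleting leaves, and $\A$ is its set of directed edges. The core has a vertex of degree at least three, and it is standard that the relation $\to$ is then strongly connected on $\A$.

For $\lambda>\rho$, let $\gamma_v(\lambda)$ be the diagonal entry of the resolvent of the universal cover at a vertex above $v$. Let $\zeta_a(\lambda)$ be the same entry at the root of the branch entered through $a$. These functions are positive and decreasing, and Schur complements give
\begin{equation}\label{e:tree}
\frac1{\zeta_a}=\lambda-\sum_{a\to b}\zeta_b,\qquad
\frac1{\gamma_v}=\lambda-\sum_{o(a)=v}\zeta_a,\qquad
\gamma_{o(a)}=\frac{\zeta_{\bar a}}{1-\zeta_a\zeta_{\bar a}}.
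\end{equation}
The second identity bounds each $\zeta_a$ by $\lambda$, so $\zeta_a$ extends continuously to $\lambda=\rho$. Let $r(\lambda)$ be the spectral radius of the matrix $H(a,b)=\zeta_a^2\one_{a\to b}$. All cycles of $\to$ lie in $\A$, so $r(\lambda)$ is also the spectral radius of the irreducible block of $H$ on $\A$.

\begin{lemma}[Edge of the Tree]\label{l:edge}
We have $r(\rho)=1$ and $1-r(\lambda)\gtrsim\sqrt{\lambda-\rho}$ for $\rho\le\lambda\le\rho+1$. Also $\zeta_a(\rho)\zeta_{\bar a}(\rho)<1$ for all $a$.
\end{lemma}
\begin{proof}
Put $\delta_a=\zeta_a(\rho)-\zeta_a(\lambda)>0$. Subtracting two copies of~\eqref{e:tree} gives
\[
(H(\lambda)\delta)_a=\delta_a\Big(1-\frac{\delta_a}{\zeta_a(\rho)}-\frac{\zeta_a(\lambda)^2(\lambda-\rho)}{\delta_a}\Big)\le\delta_a\big(1-c\sqrt{\lambda-\rho}\big)
\]
by the AM--GM inequality. This bounds $r(\lambda)$, and gives $r(\rho)\le1$.

If $\zeta_a\zeta_{\bar a}=1$ at $\rho$ for one edge, then~\eqref{e:tree} and connectivity force this for every edge. The product of $\zeta_a^2$ along one orientation of a cycle is then at least one. The irreducible block strictly contains this cycle, so $r(\rho)>1$, a contradiction.

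If $r(\rho)<1$, the implicit function theorem extends the $\zeta_a$, and hence the $\gamma_v$, to real analytic functions near $\rho$. By Stieltjes inversion, $\rho$ is then outside the spectrum of the tree, which is false.
\end{proof}

\subsection{Reduction to a Matching Problem}

Put $n=N-1$, $\eta=n^{-0.333}$ and $r=1/(1+\eta)$. Let $\Sigma=\{+\}$ if $G$ is bipartite and $\Sigma=\{+,-\}$ otherwise. We use identity matchings outside the core. The matchings on the core define a symmetric orthogonal matrix $\Pi$ on $\R^{\A}\otimes\one^\perp$, where $\one^\perp\subset\R^N$, which exchanges the blocks $a$ and $\bar a$. Diagonal matrices indexed by $\A$ act blockwise. The next lemma is a weighted Ihara--Bass formula, in the spirit of~\cite{AFH15,BC19}.

\begin{lemma}[Normal Form]\label{l:normal}
For large $n$ there are numbers $\tau_a=\tau_{\bar a}\asymp1$ and symmetric $\A\times\A$ matrices $F,\Delta$, where $F$ has zero diagonal, $\norm F\lesssim1$ and $\norm\Delta\lesssim\eta^2$, with these properties.
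\begin{enumerate}
\item If $\tau^{-1}\Pi-\sigma(F+\Delta)\otimes I$ is balanced for all $\sigma\in\Sigma$, then all new eigenvalues satisfy $|\lambda|<\rho-\eta^2$.
\item The matrix $B_0(a,b)=\tau_a^2F(a,\bar b)^2$ has row sums $r$, and $B_0/r$ has a stationary distribution with $\pi_a\asymp1$. Uniformly in $t\in[0,1]$,
\[
(I-tB_0)^{-1}=\frac{\one\pi^\top}{1-tr}+O(1),\qquad\text{and}\qquad (I+tB_0)^{-1}=O(1)\ \text{ if }-\in\Sigma .
\]
\item $c_0:=\sum_{a,b,c}\pi_a\pi_b\pi_c\,\tau_a^2\tau_b^2\tau_c^2\,F(a,b)F(b,c)F(c,a)\asymp1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{l:edge}, choose $\lambda_0=\rho+O(\eta^2)$ with $r(\lambda_0)=r$. Evaluate $\zeta$ and $\gamma$ at $\lambda_0$, and put $\lambda=\rho-\eta^2$. It suffices to make $\lambda-\sigma A$ positive definite for $\sigma\in\Sigma$, where $A$ is the new part of the adjacency matrix. In the bipartite case this uses the symmetry of its spectrum.

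Each finite tree hanging from the core has spectral radius less than $\rho$, since its $\zeta_a$ is bounded near $\rho$. Eliminating these trees subtracts a diagonal matrix, which is smooth in $\lambda$ and independent of $\sigma$. Let $(Sf)_a=f_{o(a)}$ on the core. The remaining matrix is
\[
D-S^\top WS,\qquad W=\sigma\Pi-\diag(\zeta_a),\qquad D=\diag\big(1/\gamma_v+O(\eta^2)\big).
\]
Put $j_a=1-\zeta_a\zeta_{\bar a}\asymp1$. Then $W$ is balanced, and $W^{-1}=\diag(\gamma_{o(a)})+\sigma j^{-1}\Pi$ by~\eqref{e:tree}. Apply Haynsworth's formula in both ways to $\left(\begin{smallmatrix}D&S^\top\\S&W^{-1}\end{smallmatrix}\right)$. It shows that $D-S^\top WS$ is positive definite if $W^{-1}-SD^{-1}S^\top$ is balanced. The latter matrix equals $\sigma\big(j^{-1}\Pi-\sigma(F_1+O(\eta^2))\otimes I\big)$, where $F_1(a,b)=\gamma_{o(a)}$ for distinct $a,b$ with the same origin, and $F_1(a,b)=0$ otherwise.

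Let $X$ be the left Perron vector of $H(\lambda_0)$ on $\A$, with entries summing to one. Conjugate by $C=\diag(j_a\sqrt{X_{\bar a}})$, so that $F=CF_1C$ and $\tau_a=j_a/(C_aC_{\bar a})$. This proves (1), and
\[
\tau_a^2\sum_bF(a,b)^2=\frac1{X_a}\sum_{c\to a}\zeta_c^2X_c=r .
\]
As $n\to\infty$, $B_0$ converges to an irreducible stochastic matrix. If $G$ is not bipartite, an odd cycle makes its period odd, so $-1$ is not an eigenvalue. Now (2) follows by continuity. Finally $F\ge0$ entrywise, and a core vertex of degree at least three gives (3).
\end{proof}

\section{Iterative Matching Algorithm}

\subsection{Technical Statements}

A \emph{state} of dimension $d$ consists of sets $I_a$ of $d+1$ stubs for $a\in\A$, and symmetric matrices $E^\sigma$, $\sigma\in\Sigma$, on $V=\bigoplus_aV_a$. Here $V_a$ is the space of mean-zero vectors on $I_a$, and $P_a$ is the projection onto it. A \emph{completion} matches each $I_a$ with $I_{\bar a}$, and so defines a matrix $\Pi$ on $V$. It is \emph{successful} if every $\tau^{-1}\Pi-E^\sigma$ is balanced. The initial state has $d=n$ and $E^\sigma=\sigma(F+\Delta)\otimes I$. We omit $\sigma$ when it is fixed.

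For $z\in I_a$, let $u_z$ be the unit vector in the direction of $e_z-\frac1{d+1}\one_{I_a}$. For a uniformly random $z\in I_a$,
\begin{equation}\label{e:iso}
\E u_z=0,\qquad \E u_zu_z^\top=P_a/d .
\end{equation}
A \emph{round} chooses a \emph{pivot} $z_a\in I_a$ for each $a$, matches $z_a$ with $z_{\bar a}$, and deletes the pivots. Let $U$ be the isometry with columns $u_a:=u_{z_a}$, and put $Q=I-UU^\top$. Then $QV$ is the new space. A surviving stub $z\in I_a$ gets the vector $(u_z+u_a/d)/\sqrt{1-d^{-2}}$. With $T(a,b)=\tau_a\one_{b=\bar a}$, define
\begin{equation}\label{e:round}
K=U^\top EU,\qquad R=(T^{-1}-K)^{-1},\qquad E'=Q(E+EURU^\top E)Q .
\end{equation}
Primes always refer to the next state.

\begin{lemma}[One Round]\label{l:round}
If $\norm{TK^\sigma}\le\frac12$ for all $\sigma$, then each successful completion of the new state extends to a successful completion of the old one.
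\end{lemma}
\begin{proof}
The extension satisfies $\Pi u_a=u_{\bar a}$. Hence $\tau^{-1}\Pi-E$ has the block $T^{-1}-K$ on the range of $U$, with Schur complement $\tau^{-1}\Pi'-E'$. The block is balanced, because $T^{-1}$ is balanced and $T^{-1}-tK$ is nonsingular for $0\le t\le1$.
\end{proof}

\begin{lemma}[Final Completion]\label{l:last}
If $\sum_\sigma\norm{E^\sigma}_F^4=o(d)$, a successful completion can be found in deterministic polynomial time.
\end{lemma}
\begin{proof}
A uniform permutation $P$ on the mean-zero space satisfies $\E\norm{XPY}_F^2=\norm X_F^2\norm Y_F^2/d$ by Schur's lemma. Thus a uniform completion has $\E\sum_\sigma\norm{E^\sigma\tau\Pi E^\sigma}_F^2=o(1)$. This sum is quadratic in the entries of $\Pi$, so the method of conditional expectations finds a completion attaining the bound. Then $\norm{(\tau\Pi E)^2}<1$. So $\tau^{-1}\Pi-tE$ is nonsingular for $0\le t\le1$, and it is balanced at $t=0$.
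\end{proof}

{\bf Scales:} We run rounds from $d=n$ to $d_f=\lceil n^{2/5}\rceil$. Put $\nu=n^{1/100000}$, so that $\eta^3n=\nu^{100}$. Define
\[
\alpha=\frac d{d+\eta n},\qquad\beta=1-\alpha,\qquad L=\frac{\alpha\beta}\eta,\qquad\Lambda=\nu^2L+\nu^{20},\qquad\omega=\frac{\Lambda^2}d .
\]
Let $\Gamma=\nu^{10}$ if $\beta\le\nu^{-100}$, and $\Gamma=\nu^{500}$ otherwise. When $d$ decreases by one, $\log\alpha$ and $\log\beta$ change by $-\beta/d$ and $\alpha/d$, up to $O(d^{-2})$. The \emph{window} is $d_1<d\le2d_1$, where $d_1=\lceil\nu^{14}\eta n\rceil$. Let $\ell_d$ equal $1$ for $d\ge2d_1$, equal $0$ for $d\le d_1$, and be linear in between.

{\bf Observables:} For $\sigma,\sigma'\in\Sigma$, let
\begin{gather*}
\mu^\sigma(a)=\frac{\tau_a^2}d\Tr(P_aE^\sigma),\qquad
B^{\sigma,\sigma'}(a,b)=\frac{\tau_a^2}d\Tr(P_aE^\sigma P_{\bar b}E^{\sigma'}),\\
y^{\sigma,\sigma'}(a,b,c)=\tau_a^2\tau_b^2\tau_c^2\Tr(P_aE^\sigma P_bE^{\sigma'}P_cE^\sigma).
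\end{gather*}
For a stub $z\in I_a$, let
\[
s_z=\tau_a^2\ip{u_z}{Eu_z},\qquad x_z=\tau_a^2\norm{Eu_z}^2,\qquad v_z=(x_z-1)_+ .
\]
For a function $f$ on stubs, $\av f$ is its mean when $a$ is drawn from $\pi$ and $z$ is uniform in $I_a$.

{\bf The Free Trajectory:} Let $\Psi^\pm=d\,(nI\mp(n-d)B_0)^{-1}$ and $\bar B^\pm=\pm B_0\Psi^\pm$. The target for $B^{\sigma,\sigma'}$ is $\bar B^{\sigma\sigma'}$. With the subscript $n$ denoting initial values, the other targets are
\[
\bar\mu^\sigma=\ell_d\,\frac nd\,\Psi^+\mu^\sigma_n,\qquad
\bar y^{\sigma,\sigma'}=(\Psi^+\otimes\Psi^{\sigma\sigma'}\otimes\Psi^{\sigma\sigma'})\,y_n^{\sigma,\sigma'} .
\]
We measure vectors and tensors in the norm of $\ell^2(\pi)$ and its tensor powers, and $B$ in the Hilbert--Schmidt norm on $\ell^2(\pi)$. As an operator on this space, $B_0$ has norm $r$, so $\bar B^\pm$ has norm at most $\alpha$. Moreover $\bar B^+\one=\alpha\one$, $\pi^\top\bar B^+=\alpha\pi^\top$, and
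\begin{equation}\label{e:psi}
(\Psi^\pm)'=\Big(1-\frac1d\Big)\Big(I-\frac{\bar B^\pm}d\Big)^{-1}\Psi^\pm,\qquad
\Psi^+=\frac\alpha r\one\pi^\top+O\Big(\frac dn\Big),\qquad\Psi^-=O\Big(\frac dn\Big).
\end{equation}
The matrix $\Psi^-$ is used only if $-\in\Sigma$.

{\bf The Potential:} Let $k_0=200004$ and $q=2\lceil\log\log n\rceil$. Put $\varphi(s)=s^2/\Gamma+\nu^4s^4$ and $\psi(v)=v^2+v^q$. The tolerances are
\[
b_1=\nu^{-5}\eta\beta,\quad b_2=\nu^{-1}\alpha\beta,\quad b_3=\beta^{1/2}dL,\quad b_4=\nu^2dL^2,\quad b_{k_0}=\Lambda^{k_0},\quad b_v=\frac{\nu^{-4}\beta^3}{(1+\sqrt\alpha)^4}.
\]
Summing each term over all its signs, define
\[
\Phi=\sum\Big(\frac{\norm{\mu-\bar\mu}^2}{b_1^2}+\frac{\norm{B-\bar B}^2}{b_2^2}+\frac{\norm{y-\bar y}^2}{b_3^2}+\frac{\Tr E^4}{b_4}+\frac{\Tr E^{k_0}}{b_{k_0}}+(d+1)\av{\varphi(s)}+\frac{\av{\psi(v)}}{b_v}\Big).
\]
We write $X\prec Y$, or $X=\tilde O(Y)$, for $|X|\le n^{o(1)}Y$, uniformly over the states considered. Note that $q^{O(q)}\prec1$ and $n^{1/q}\prec1$.

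\begin{proposition}[Expected Potential Increase]\label{p:step}
Suppose $d_f<d\le n$ and $\Phi\le1$. There is a distribution on rounds with $\norm{TK^\sigma}\le\frac12$ for all $\sigma$, under which the mean of $\Phi'$ is at most $\Phi+\tilde O(\nu^{-1/2}/d)$.
\end{proposition}

\subsection{The Algorithm}

\begin{framed}{\bf Iterative Matching Algorithm}
\begin{itemize}
\item Start from $d=n$ and $E^\sigma=\sigma(F+\Delta)\otimes I$.
\item While $d>d_f$: among all choices of pivots with $\norm{TK^\sigma}\le\frac12$ for all $\sigma$, take one minimizing $\Phi'$, and update by~\eqref{e:round}.
\item Match the remaining stubs by Lemma~\ref{l:last}.
\end{itemize}
\end{framed}

We deduce the theorem now and prove Proposition~\ref{p:step} in Section~\ref{s:analysis}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Initially $\mu=\bar\mu$, $y=\bar y$, $B-\bar B=O(\eta^2)$, $s_z=O(\eta^2)$, $x_z=r+O(\eta^2)<1$ and $\norm E\lesssim1$. Hence $\Phi=o(1)$. The increments in Proposition~\ref{p:step} sum to $o(1)$, so $\Phi\le1$ throughout. At $d=d_f$, the bound on $B$ gives $\norm E_F^2\lesssim d\alpha\le d^2/(\eta n)$. Thus $\norm E_F^4/d\lesssim n^{-0.134}$, and Lemma~\ref{l:last} applies. Lemmas~\ref{l:round} and~\ref{l:normal} give the eigenvalue bound, since $\eta^2\ge N^{-0.666}$.

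Each round tests at most $N^{|\A|}$ choices. For bit complexity, replace $\lambda$ and the $\zeta_a$ in Lemma~\ref{l:normal} by rationals within $n^{-10}$, rounding $\lambda$ down. The matrix identities there hold for arbitrary nearby values. After adjusting $C$ to keep $\tau$ fixed, this only changes $\Delta$ by $O(n^{-10})$. Conjugation by $C$ commutes with every round. So, up to $C$, each state is a Schur complement of one rational matrix, and has polynomial bit size. It suffices to evaluate $\Phi$ and $\norm{TK}$ to within $n^{-2}$, because the rounds constructed below have $\norm{TK}=o(1)$.
\end{proof}

\section{Analysis of the Potential Increase}\label{s:analysis}

Assume $\Phi\le1$. Fix an edge $e\in\A$. The strength of the bias is
\[
\theta=-\frac{\tau_e^3\,(\pi^\top\mu_n^+)\,d^2}{2c_0d_1}\quad\text{in the window},\qquad\theta=0\quad\text{otherwise}.
\]
Put $m=(\ell_d+\nu^{-5})\eta\beta$ and $\xi=m\Lambda+(1+|\theta|)\omega$.

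\begin{lemma}[Comparison of Scales]\label{l:scales}
We have $L\gtrsim1$ and
\begin{gather*}
\Gamma^2\le\Lambda\lesssim\nu^{20}L,\qquad\nu^6(1+\theta^2)+m^2d\lesssim\nu^{-4}\Gamma,\qquad d\alpha\beta^2\ge n^{1/8},\\
\omega\lesssim\nu^{-60}\alpha\beta^3,\qquad\Lambda/d\lesssim\nu^{-80}\eta\beta,\qquad\xi\lesssim\nu^{-3}\beta^{3/2}.
\end{gather*}
\end{lemma}
\begin{proof}
Both $L$ and $d\alpha\beta^2$ first increase and then decrease with $d$, so lower bounds follow from the endpoints. This gives $L\gtrsim1$, $d\alpha\beta^2\ge n^{1/8}$, and $L\ge n^{1/20}$ when $\beta>\nu^{-100}$. In the window, $\beta\asymp\nu^{-14}$, $|\theta|\lesssim\eta^2d_1\lesssim\nu^{114}$ and $\Lambda\lesssim\nu^2L$. Also $m^2d\lesssim\nu^{100}\beta$. The first line follows.

The identities $L^2/d=\nu^{-100}\alpha\beta^3$ and $L/d=\nu^{-100}\eta\beta^2$ bound $\omega$ and $\Lambda/d$. In the window they give $|\theta|\omega\lesssim\nu^{18}\beta^3\lesssim\nu^{-3}\beta^{3/2}$. Finally $m\Lambda\lesssim\nu^2\beta^2(\ell_d+\nu^{-5})+\nu^{20}\eta\beta$, where $\ell_d\beta^{1/2}\lesssim\nu^{-7}$ and $\beta\ge\eta/2$.
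\end{proof}

We use this lemma freely. The bound $\Phi\le1$ gives
\begin{gather*}
\norm E\le\Lambda,\qquad x_z\prec1,\qquad|s_z|\lesssim\nu^{-1},\qquad\av{s^2}\lesssim\Gamma/d,\qquad\av{\psi(v)}\lesssim\nu^{-4}\beta^3,\\
\norm\mu\lesssim m,\qquad B=\bar B+O(\nu^{-1}\alpha\beta),\qquad\Tr E^2\lesssim d\alpha,\qquad\norm y\lesssim dL .
\end{gather*}
Let $W_j$ denote any product of projections $P_a$ and $j$ matrices $E^\sigma$. Write $\norm W_1$ for the trace norm, and $\norm W_\circ=\max_{z,z'}|\ip{u_z}{Wu_{z'}}|$. For $j\ge2$,
\begin{equation}\label{e:words}
\norm{W_j}_\circ\prec\Lambda^{j-2},\qquad\norm{W_j}_1\lesssim\Lambda^{j-2}d\alpha,\qquad\norm{W_j}_F^2\lesssim\Lambda^{2j-2}d\alpha .
\end{equation}

\subsection{The Random Round}

Let $\E$ denote expectation over independent uniform pivots. We call $\ip{u_b}{Wu_c}$ a \emph{form}, and call it \emph{diagonal} if $b=c$. By~\eqref{e:iso}, an off-diagonal form has mean zero and second moment at most $\norm W_F^2/d^2$. Every form of $W_2$ has second moment $\tilde O(\alpha)$, and $\E\norm K^2\lesssim\Gamma/d$.

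A round is \emph{good} if, for all signs, all $b\ne c$ and all stubs $z$,
\[
|K_{bc}|\le\frac{\nu^{-3}}{1+|\theta|},\qquad|\ip{u_z}{Eu_b}\ip{u_z}{Eu_c}|\le\nu^{-3}.
\]
On a good round $\norm K\lesssim\nu^{-1}$, so $\norm{TK}=o(1)$ and $R=T+TKT+O(\norm K^2)$. Put $K_*=\sum_\sigma K^\sigma_{e\bar e}$. Our distribution has density $w$ proportional to $\one_{\rm good}(1+\theta K_*)$, and $\Ew$ denotes its expectation.

\begin{lemma}[Density]\label{l:density}
We have $0\le w\le1+O(\nu^{-3})$. For each $a$ and each value of $z_a$,
\[
\E\big[\,|w-1-\theta K_*|\;\big|\;z_a\big]+\E\big[(w-1)^2\;\big|\;z_a\big]\prec\nu^{-4}\Gamma/d,\qquad\E[w\mid z_a]=1+O(\Gamma/d).
\]
\end{lemma}
\begin{proof}
On a round that is not good, $1+|\theta K_*|$ is at most a constant times
\[
\nu^6\sum_\sigma\sum_{b\ne c}\Big((1+\theta^2)K_{bc}^2+\sum_z\ip{u_z}{Eu_b}^2\ip{u_z}{Eu_c}^2\Big).
\]
Given any one pivot, this has mean $\tilde O(\nu^6(1+\theta^2)/d)$, by~\eqref{e:iso} and $x_z\prec1$. Also $\E[K_*\mid z_a]=0$ and $\E[K_*^2\mid z_a]\prec1/d$. So the normalizing constant is $1+\tilde O(\nu^{-4}\Gamma/d)$, and all claims follow.
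\end{proof}

\subsection{First-Order Terms}

\begin{lemma}[First-Order Terms]\label{l:first}
For a matrix $W$ on $V$, let $\mathcal I(W)=\Tr(RU^\top WU)$. Then
\begin{align*}
\Ew\mathcal I(W)={}&\frac1d\sum_b\mu(\bar b)\Tr(P_bW)+\frac{\theta\tau_e}{d^2}\sum_{\sigma'}\Tr\big((P_eWP_{\bar e}+P_{\bar e}WP_e)E^{\sigma'}\big)\\
&+O\Big(\frac{\Lambda\norm W_1}{d^2}\Big)+\tilde O\Big(\frac{\Gamma\norm W_\circ}d\Big).
\end{align*}
In particular,
\[
\Ew\mathcal I(W)\prec\frac{\xi\norm W_1}{\Lambda d}+\frac{\Gamma\norm W_\circ}d,\qquad\Ew\mathcal I(W)^2\lesssim\frac{\norm W_F^2}{d^2}+\frac{\Gamma\norm W_\circ^2}d .
\]
\end{lemma}
\begin{proof}
Expand $R=T+TKT+O(\norm K^2)$. The part from $T$ is a sum of off-diagonal forms. By Lemma~\ref{l:density} we may replace $w$ by $1+\theta K_*$ in it, and~\eqref{e:iso} then gives the term with $\theta$.

The part from $TKT$ is $\sum_{b,c}\tau_b\tau_cK_{\bar b\bar c}\ip{u_c}{Wu_b}$. By Cauchy--Schwarz, replacing $w$ by $1$ costs $\tilde O(\Gamma\norm W_\circ/d)$. The terms $b=c$ then give the first sum, since $z_b$ and $z_{\bar b}$ are independent. The terms $c=\bar b$ give $O(\Lambda\norm W_1/d^2)$, and the others vanish. The remainder costs $\Gamma\norm W_\circ/d$. For the second moment, use $R=T+O(\norm K)$.
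\end{proof}

\subsection{Traces of Order at Most Three}

For $Y=\Tr(P_{a_1}E_1\cdots P_{a_j}E_j)$, where each $E_i$ has its own sign,
\begin{equation}\label{e:cuts}
Y'=\Tr\prod_{i=1}^j\big(P_{a_i}-u_{a_i}u_{a_i}^\top\big)\big(E_i+E_iUR_iU^\top E_i\big).
\end{equation}
Choosing the second summand of a factor is a \emph{$P$-cut} or an \emph{$E$-cut}. A term with $c\ge1$ cuts is a sum of cyclic products of $c$ forms and entries of $R$. A form of $W_1$ is an entry of $K$ or zero.

\begin{lemma}[Loop Equations]\label{l:loop}
Up to errors $\epsilon_1,\epsilon_2,\epsilon_3$,
\begin{align*}
\Ew\mu'(a)&=\mu(a)+\frac1d\Big((B\mu)(a)+\frac{2\theta}{\tau_e^3d^2}\sum_{\sigma'}y^{\sigma,\sigma'}(a,\bar e,e)\Big),\\
\Ew B'&=B+\frac{B^2-B}d,\qquad\qquad\Ew y'=y+\frac1d\sum_{i=1}^3(B_{(i)}-I)\,y .
\end{align*}
Here $B=B^{\sigma,\sigma}$ in the first line, and $B_{(1)},B_{(2)},B_{(3)}$ are $B^{\sigma,\sigma},B^{\sigma,\sigma'},B^{\sigma,\sigma'}$ acting on the three indices of $y^{\sigma,\sigma'}$. The errors satisfy $\norm{\epsilon_j}\prec\nu^{-1}b_j/d$. The increments of $\mu,B,y$ have second moments $\tilde O(\nu^{-1}b_j^2/d)$, for $j=1,2,3$ respectively.
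\end{lemma}
\begin{proof}
{\bf Order one.} Here $Y'-Y=\mathcal I(EP_aE)-K_{aa}-(KRK)_{aa}$. The last two terms have mean $-Y/d+\tilde O(\Gamma/d)$. Lemma~\ref{l:first} handles the first with error $\tilde O(\Lambda/d)$, and $\Ew(Y'-Y)^2\prec\Lambda^2/d$. After dividing by $d-1$, both claims follow from $\Lambda/d\lesssim\nu^{-80}\eta\beta$.

{\bf Orders two and three.} We list the terms of~\eqref{e:cuts}. Put $\kappa_2=\sqrt{\Gamma\alpha/d}$ and $\kappa_3=\Lambda\sqrt{\Gamma/d}$.
\begin{itemize}
\item One $E$-cut gives $\mathcal I(W_{j+1})$, with mean $\tilde O(\Lambda^{j-2}(\xi\alpha+\omega))$ and second moment $\tilde O(\Lambda^{2j}/d)$.
\item One $P$-cut gives a diagonal form with mean $-Y/d+\tilde O(\kappa_j)$, by Cauchy--Schwarz and Lemma~\ref{l:density}.
\item For two $E$-cuts, replacing $R$ by $T$ and $w$ by $1$ costs $\tilde O(\kappa_j)$. The two forms are then both off-diagonal or both diagonal. The first case contributes $O(\Lambda^{j-2}\omega)$ by Cauchy--Schwarz. In the second case they use the independent pivots $z_b,z_{\bar b}$, so the mean factors by~\eqref{e:iso}. This gives the terms $B^2$ and $B_{(i)}y$.
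\item For $j=2$, each remaining term contains an entry of $K$ and a second factor that is an entry of $K$ or a form of $W_2$. Its mean is $\tilde O(\kappa_2)$.
\item For $j=3$, a remaining term containing an entry of $K$ is $\tilde O(\Lambda\norm K)$. The other terms have three $E$-cuts, or a $P$-cut and the opposite $E$-cut, and all their forms are of $W_2$. After replacing $R$ by $T$, one of these forms is off-diagonal, because $T$ exchanges $b$ and $\bar b$ an odd number of times. In both cases the mean is $\tilde O(\kappa_3)$.
\end{itemize}
Apart from single $E$-cuts, all terms have second moment $\tilde O(\alpha)$ for $j=2$ and $\tilde O(\Lambda^2)$ for $j=3$.

It remains to compare scales, using $d\alpha\beta^2\ge n^{1/8}\gg\nu^{100}\Gamma$. For $j=2$ we divide by $d-1$, and
\[
\xi\alpha+\omega+\kappa_2\lesssim\nu^{-2}\alpha\beta,\qquad\omega^2+\alpha/d\lesssim\nu^{-3}\alpha^2\beta^2 .
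\]
For $j=3$,
\[
\Lambda(\xi\alpha+\omega)+\kappa_3\lesssim\nu^{-1}\beta^{1/2}L,\qquad\Lambda^6/d+\Lambda^2\lesssim\nu^{-1}\beta dL^2 .\qedhere
\]
\end{proof}

\begin{lemma}[Tracking]\label{l:track}
Each of the first three terms of $\Phi$ increases in $\Ew$-mean by at most $\tilde O(\nu^{-1}/d)$.
\end{lemma}
\begin{proof}
Let $Z$ be the deviation of an observable from its target, with tolerance $b$. Suppose that $Z'=\mathcal LZ+\varsigma$, where $\mathcal L$ is a deterministic linear map and
\[
\norm{\mathcal L}\le\frac{b'}b+O(d^{-2}),\qquad\norm{\Ew\varsigma}\prec\frac{\nu^{-1}b}d,\qquad\Ew\norm\varsigma^2\prec\frac{\nu^{-1}b^2}d .
\]
Expanding the square then proves the claim. The bound on the second moment follows from Lemma~\ref{l:loop}, since the deterministic one-step changes satisfy it too. We check the other two conditions, using~\eqref{e:psi} for the targets.

For $B$, take $\mathcal LZ=Z+(\bar BZ+Z\bar B-Z)/d$. Its norm is at most $1+(\alpha-\beta)/d$, which is the growth of $b_2$. The extra drift is $Z^2/d+O(\alpha/d^2)$.

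For $y$, take $\mathcal L=I+\sum_i(\bar B_{(i)}-I)/d$. Its norm is at most $1-3\beta/d$, while $b_3$ changes by the factor $1+(\alpha/2-2\beta)/d+O(d^{-2})$. The extra drift is $O(b_2L+L/d)$.

For $\mu$, take $\mathcal L=I+\bar B^+/d$. Its norm is at most $1+\alpha/d$, which is the growth of $b_1$. Replacing $B$ by $\bar B^+$ costs $b_2m/d\lesssim\nu^{-1}b_1/d$. Outside the window nothing else is needed. In the window, the decrease of $\ell_d$ moves the target by
\begin{equation}\label{e:push}
-\frac{\sigma n}{d\,d_1}\Big((\pi^\top\mu_n^+)\one+O(\nu^{-14}\eta^2)\Big).
\end{equation}
There~\eqref{e:psi} and $b_3\lesssim\nu^{-7}n$ give $y^{\sigma,\sigma}(a,\bar e,e)=\sigma c_0n+O(\nu^{-7}n)$ and $y^{\sigma,-\sigma}=O(\nu^{-7}n)$. By the choice of $\theta$, the bias in Lemma~\ref{l:loop} equals~\eqref{e:push} up to $O(\nu^{-7}\eta\beta/d)$, for both signs. This error is $O(\nu^{-2}b_1/d)$.
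\end{proof}

\subsection{Higher Moments}

\begin{lemma}[Higher Moments]\label{l:high}
For $k\in\{4,k_0\}$, we have $\Ew\Tr(E')^k/b_k'\le\Tr E^k/b_k+\tilde O(\nu^{-1}/d)$.
\end{lemma}
\begin{proof}
Since $b_k'/b_k\ge1-k\beta/d-O(d^{-2})$, it suffices to show, with $\bar X=b_k/d$, that
\[
\Ew\Tr(E')^k\le(1-k\beta/d)\Tr E^k+\tilde O(\nu^{-1}\bar X).
\]
Expand $\Tr\big((I-UU^\top)(E+EURU^\top E)\big)^k$ into cuts. Put $X=\sum_a\ip{u_a}{E^ku_a}$, so that $\E X=\Tr E^k/d\le\bar X$. H\"older's inequality for the spectral measures of the $u_a$ gives
\begin{equation}\label{e:holder}
\ip{u_b}{E^ju_c}\prec X^{(j-2)/(k-2)}\qquad(2\le j\le k).
\end{equation}

{\bf One cut.} The $P$-cuts give $-kX$, with mean $-k\Tr E^k/d+O(\nu^{-1}\bar X)$ by Lemma~\ref{l:density}. The $E$-cuts give $k\,\mathcal I(E^{k+1})$, with mean $\tilde O(\xi\bar X+\Gamma\Lambda^{k-1}/d)=\tilde O(\nu^{-1}\bar X)$.

{\bf Two $E$-cuts.} The two forms have exponents $i,j\ge2$ with $i+j=k+2$. By~\eqref{e:holder} and Lemma~\ref{l:density}, replacing $R$ by $T$ and $w$ by $1$ costs $\tilde O(\nu^{-1}\bar X)$. For $i\le j$, off-diagonal pairs contribute at most
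\[
\norm{E^i}_F\norm{E^j}_F/d^2\lesssim\sqrt d\,\Lambda^{k/2+1}\sqrt{b_k}/d^2\lesssim\nu^{-1}\bar X .
\]
Diagonal pairs contribute
\[
\frac k{2d^2}\sum_{i=2}^k\sum_b\tau_b^2\Tr(P_bE^i)\Tr(P_{\bar b}E^{k+2-i}).
\]
The terms $i=2$ and $i=k$ sum to $k(\alpha+O(\nu^{-1}))\Tr E^k/d$. For the others, recall that $|\Tr(P_bE^3)|\lesssim dL$. If $k=4$, they are $O(L^2)=O(\nu^{-2}\bar X)$. If $k=k_0$, a term with exponents $3$ and $k-1$ is $O(Ld^{1/k}\Lambda^{k-1}/d)=O(\nu^{-1}\bar X)$. For $i,j\ge4$, interpolation between the fourth and $k$-th moments bounds the term by
\[
d^{-2}b_4b_k(b_4/b_k)^{2/(k-4)}\le\nu^{-2}d^{2/(k-4)}\bar X\le\nu^{-1}\bar X .
\]

{\bf Remaining terms.} Consider a term with $c_P$ $P$-cuts, $c_E$ $E$-cuts, and $c_1$ forms that are entries of $K$. The total power of $X$ from~\eqref{e:holder} is $(k-c_E-2c_P+c_1)/(k-2)$. If $c_1=0$, this is at most $1-1/(k-2)$. By Jensen's inequality the mean is then $\tilde O(\bar X^{1-1/(k-2)})=\tilde O(\nu^{-1}\bar X)$. If $c_1\ge1$, then $c_P\ge1$, and either all forms are entries of $K$ or $c_1\le c_P+c_E-1$. The power is then at most one, and the term is $\tilde O(\nu^{-1}(1+X))$.
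\end{proof}

\subsection{Diagonal Entries}

For $z\in I_a$, define
\[
g=U^\top Eu_z,\qquad h=U^\top E^2u_z,\qquad p_b=\tau_a^2g_b^2,\qquad J_z(f)=\sum_bp_bf_{z_{\bar b}} .
\]
We have $\sum_bp_b\le x_z$, $\E\norm g^2\prec1/d$ and $\E\norm h^2\prec\omega$. For every fixed round we also have $\av{\norm g^2}\prec1/d$ and $\av{\norm h^2}\prec\omega$.

Put $x_z(b)=\tau_a^2\norm{P_bEu_z}^2=d\,\E p_b$. Its mean over $I_a$ is $B(a,\bar b)$. Convexity and independence give, for $1\le t\le q$,
\begin{equation}\label{e:J1}
\Ew|J_z(f)|^t\le\frac{1+O(\nu^{-3})}d\,x_z^{t-1}\sum_bx_z(b)\,\E|f_{z_{\bar b}}|^t .
\end{equation}
Now use $x_z^{t-1}x_z(b)\le x_z(b)+2^t(v_z+v_z^t)$ and $\pi^\top\bar B^+=\alpha\pi^\top$. This gives
\begin{equation}\label{e:J2}
\av{\Ew|J(f)|^t}\le\frac{\alpha+O(\nu^{-1})}d\av{|f|^t},\qquad\av{(d\,\Ew|J(f)|)^2}\le(\alpha+O(\nu^{-1}))\av{f^2},
\end{equation}
where the second bound also uses Cauchy--Schwarz.

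Split $K=K_{\rm diag}+K_{\rm off}$, and put $\delta=\norm{K_{\rm off}}+\sum_{b\ne c}|K_{bb}K_{cc}|$. Since $T$ has zero diagonal, on good rounds
\begin{equation}\label{e:delta}
R=T+TK_{\rm diag}T+O(\delta),\qquad\norm{KRK}\lesssim\delta .
\end{equation}
Moreover $\E\delta^2\lesssim1/d$, $\E[\delta^2\mid z_b]\prec\nu^{-2}\Gamma/d$ and $\Ew\delta^4\lesssim\nu^{-6}/d$.

\begin{lemma}[Diagonal Entries]\label{l:diag}
The term $(d+1)\av{\varphi(s)}$ increases in $\Ew$-mean by at most $\tilde O(\nu^{-1/2}/d)$.
\end{lemma}
\begin{proof}
An increase of $\Gamma$ only decreases $\varphi$, so we keep $\Gamma$ fixed. For a surviving stub,
\[
s_z'=s_z+\tau_a^2g^\top Rg+\tilde O(\norm g/d+d^{-2}),
\]
where the last term comes from the change of $u_z$. By~\eqref{e:delta}, the increment is $t=J+\epsilon$, with $J=J_z(s)$ and
\[
\epsilon=\tau_a^2g^\top Tg+O(\delta\norm g^2)+\tilde O(\norm g/d+d^{-2}).
\]
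We expand $\varphi(s+t)=\varphi(s)+\dot\varphi(s)t+t^2/\Gamma+\nu^4(6s^2t^2+4st^3+t^4)$, where $\dot\varphi$ is the derivative.

{\bf Linear term.} We claim that $\Ew[t\one_{z\ne z_a}]\prec\nu^{-1}\sqrt\Gamma\,d^{-3/2}$. Conditioning on $z_b$ in Lemma~\ref{l:density} gives $\Ew J\prec m/d+\Gamma/d^2$. The term $g^\top Tg$ has uniform mean zero and second moment $\tilde O(d^{-2})$, so its $\Ew$-mean is $\tilde O(\nu^{-2}\sqrt\Gamma\,d^{-3/2})$. For $\delta g_b^2$, condition on $z_b$. The event $z=z_a$ has probability $O(1/d)$, and on it $g^\top Rg=(KRK)_{aa}=O(\delta)$. This proves the claim. Since $\av{|\dot\varphi(s)|}\lesssim(\Gamma d)^{-1/2}$, the linear term contributes $\tilde O(\nu^{-1}d^{-2})$ to $\av\varphi$.

{\bf Higher terms.} The definition of a good round gives $|g^\top Tg|\lesssim\nu^{-3}$. Hence
\[
\av{\Ew\epsilon^2}\prec d^{-2},\qquad\av{\Ew\epsilon^4}\prec\nu^{-6}d^{-2},\qquad\Ew t^2\prec\Gamma d^{-2}\ \text{ for each }z .
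\]
By~\eqref{e:J2}, $\av{\Ew J^2}\lesssim\Gamma d^{-2}$ and $\av{\Ew J^4}\lesssim\nu^{-4}d^{-2}$. The terms with $s^2t^2$ and $st^3$ are therefore $\tilde O(\nu^2\Gamma d^{-5/2})$, by Cauchy--Schwarz. By H\"older's inequality, the other two contribute
\[
\av{\Ew\varphi(J)}+\tilde O(\nu^{-1/2}d^{-2})\le\av{\varphi(s)}/d+\tilde O(\nu^{-1/2}d^{-2}).
\]
So the surviving stubs add at most $\av{\varphi(s)}+\tilde O(\nu^{-1/2}/d)$ to the term. Deleting the pivots removes $(1-O(\Gamma/d))\av{\varphi(s)}$ in mean, by Lemma~\ref{l:density}.
\end{proof}

\subsection{Row Norms}

\begin{lemma}[Row Norms]\label{l:rows}
The term $\av{\psi(v)}/b_v$ increases in $\Ew$-mean by at most $\tilde O(\nu^{-1/2}/d)$.
\end{lemma}
\begin{proof}
Put $\mathcal F=\av{\psi(v)}\le b_v$. Since $b_v'/b_v=1+(\alpha+2\sqrt\alpha)/d+O(d^{-2})$, it suffices to show that
\begin{equation}\label{e:rowgoal}
\Ew\mathcal F'\le\Big(1+\frac{\alpha+2\sqrt\alpha}d\Big)\mathcal F+\tilde O(\nu^{-1/2}b_v/d).
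\end{equation}
Deleting the pivots, with the $\psi(v_z)$ held fixed, changes $\mathcal F$ in mean by $O(\Gamma\mathcal F/d^2)$. We may therefore consider only the increments of surviving stubs.

{\bf The increment.} We have $\norm{Q(E+EURU^\top E)u_z}^2=\norm{Eu_z+EURg}^2-\norm{g+KRg}^2$. Expanding, and accounting for the change of $u_z$, gives
\[
x_z'\le x_z+\sum_bp_b(x_{z_{\bar b}}-1)+\epsilon,\qquad\epsilon=2\tau_a^2\ip h{Rg}+\epsilon_0,
\]
where
\[
0\le\epsilon_0\prec\norm K\norm g^2+\sum_{b\ne c}|g_bg_c\ip{u_{\bar b}}{E^2u_{\bar c}}|+\frac{\norm g+\norm h}d+\frac1{d^2}.
\]
Thus $v_z'\le(v_z+J+\epsilon)_+$, with $J=J_z(v)\ge0$. Write $\epsilon=\chi+\epsilon_1$, where $\chi=2\tau_a^2\ip h{Tg}$. Then
\begin{equation}\label{e:eps}
\epsilon_1\prec\nu^{-1},\qquad\Ew\chi^2\prec\omega/d,\qquad\Ew\epsilon_1^2\prec\nu^{-2}/d,\qquad\av{\Ew\epsilon_1^2}\prec\omega/d .
\end{equation}

{\bf The drift.} Put $\iota_z=d\,\Ew\norm K\norm g^2$. Then $\iota_z\prec\nu^{-1}$, and Cauchy--Schwarz gives $\av{\iota^2}\prec\Gamma/d$. We claim that
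\[
D_z:=d\,\big|\Ew[\epsilon\one_{z\ne z_a}]\big|\prec\frac{\xi\norm{E^2u_z}}\Lambda+\sqrt\omega+\iota_z+|s_z| .
\]
Expand $R$ by~\eqref{e:delta}. In the part from $T$, replacing $w$ by $1+\theta K_*$ costs $\tilde O(\Gamma d^{-3/2})$, by conditioning on the pivot in $g_b$ and using $h\prec1$. The resulting mean is $\tilde O(|\theta|\Lambda\norm{E^2u_z}/d^2)$. The part from $TK_{\rm diag}T$ has mean $\tilde O(m\norm{E^2u_z}/d+\Gamma d^{-3/2})$. For the remainder, Cauchy--Schwarz gives
\[
\E\norm g\norm h\delta\prec d^{-1/2}\Big(\big(\E\norm h^2\norm{K_{\rm off}}^2\big)^{1/2}+\Gamma/d\Big)\prec\sqrt\omega/d .
\]
Similarly $\Ew\epsilon_0\prec(\iota_z+\sqrt\omega)/d$. Finally, given $z_a=z$, the vector $g$ is a column of $K$, and its norm has mean $\tilde O(|s_z|+d^{-1/2})$. This proves the claim. Since $\av{\norm{E^2u_z}^2}\lesssim\nu^2L^2\le\nu^{-2}\Lambda^2$, we get
\begin{equation}\label{e:D}
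D_z\prec\nu^{-1},\qquad\av{D^2}\prec\nu^{-2}\xi^2+\omega\lesssim\nu^{-4}b_v .
\end{equation}

{\bf The square.} Expand $(v+J+\epsilon)^2$. By~\eqref{e:J2}, the terms $2vJ+J^2$ contribute at most $(2\sqrt\alpha+\alpha+O(\nu^{-1/2}))\av{v^2}/d$. By~\eqref{e:eps}, \eqref{e:D} and Cauchy--Schwarz, the terms containing $\epsilon$ contribute $\tilde O(\nu^{-2}b_v/d)$.

{\bf The $q$-th power.} With $t=J+\epsilon$, the binomial theorem and convexity give
\[
(v+t)^q\le v^q+qv^{q-1}t+2^q\big(v^{q-2}t^2+v|t|^{q-1}\big)+3J^q+(q+1)^q|\epsilon|^q .
\]
By~\eqref{e:J2}, the term $3J^q$ contributes at most $(3\alpha+O(\nu^{-1}))\av{v^q}/d$, and $3\alpha\le\alpha+2\sqrt\alpha$. By~\eqref{e:J1}, the terms $v^{q-1}J$, $v^{q-2}J^2$ and $vJ^{q-1}$ contribute $\tilde O(\mathcal F^{3/2}/d)$. The terms $v^{q-1}\epsilon$ and $v^{q-2}\epsilon^2$ contribute $\tilde O(\nu^{-1}\mathcal F/d)$, by the bounds for each $z$ in~\eqref{e:eps} and~\eqref{e:D}.

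It remains to bound $v|\epsilon|^{q-1}+|\epsilon|^q$. Since $|\epsilon_1|\le1$, the part from $\epsilon_1$ contributes $\tilde O(\omega/d)$. For $\chi$, the inequality $|h_{\bar b}g_b|\lesssim x_z\sqrt{x_{z_{\bar b}}}$ gives
\[
v|\chi|^{q-1}+|\chi|^q\le C^q\sum_bg_b^2h_{\bar b}^2\,(1+\psi(v_z))\,(1+\psi(v_{z_{\bar b}})).
\]
Integrate $g_b^2$ over $z_b$ first. In the term containing both factors $\psi$, use $h\prec1$. In the other terms, average $h_{\bar b}^2$ over whichever of $z,z_{\bar b}$ carries no factor $\psi$. The total is $\tilde O((\omega+\mathcal F^2)/d)$. Since $\mathcal F\lesssim\nu^{-4}$ and $\omega\lesssim\nu^{-56}b_v$, this proves~\eqref{e:rowgoal}.
\end{proof}

\subsection{Putting Together}

\begin{proof}[Proof of Proposition~\ref{p:step}]
The density $w$ is supported on good rounds, where $\norm{TK^\sigma}=o(1)$. Lemmas~\ref{l:track}, \ref{l:high}, \ref{l:diag} and~\ref{l:rows} bound the mean increase of each of the finitely many terms of $\Phi$ by $\tilde O(\nu^{-1/2}/d)$.
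\end{proof}

\end{document}
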